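\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[a4paper,text={6.1in,8.6in},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[The maximal order of robust tangencies]{The maximal order of robust tangencies\\ of large codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
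\subjclass[2020]{37C29, 37C20, 37D30, 37G25.}
\keywords{homoclinic tangencies, order of contact, blenders, jets, free Lie algebras}

\begin{abstract}
We determine all the indices, codimensions and orders of contact for which a homoclinic tangency can be robust. For tangencies of codimension $c$ in dimension $2c$, the maximal order is given by an explicit sequence and grows like $\log_2\log_2 c$.
\end{abstract}

\maketitle

\section{Robust tangencies and their order of contact}

Hyperbolic sets persist under perturbation, and Newhouse~\cite{New70,New79} discovered that a non-transverse intersection of their invariant manifolds may persist with them. This paper determines how flat such a persistent intersection can be.

Let $f$ be a diffeomorphism of a closed manifold $\M$ of dimension $d$. Let $\Lambda$ be a transitive hyperbolic set of \emph{type} $(s,u)$, that is, with $\dim E^s=s\ge1$ and $\dim E^u=u\ge 1$. A \emph{homoclinic tangency} of $\Lambda$ is a point $Y\in W^u(P)\cap W^s(Q)$, with $P,Q\in\Lambda$, at which
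$$c=\dim\big(T_YW^u(P)\cap T_YW^s(Q)\big)>0 .$$
The integer $c\le\min\{s,u\}$ is its \emph{codimension}, or corank. The tangency has \emph{order at least $n$} if $W^u(P)$ and $W^s(Q)$ contain $c$-dimensional discs through $Y$ with the same $n$-jet at $Y$. We then call it a \emph{$(c,n)$-tangency}. Every tangency has order at least one, and a cubic tangency of curves has order two. We say that $\Lambda$ has a \emph{$C^r$-robust $(c,n)$-tangency}, $n\le r\le\infty$, if the continuation $\Lambda_g$ has a $(c,n)$-tangency for every $g$ in a $C^r$-neighborhood of $f$.

The tangencies of Newhouse have codimension one, as do the $C^1$-robust ones of~\cite{Asa08,BD12}. Barrientos and Raibekas~\cite{BR17} obtained $C^2$-robust tangencies of each codimension $c\le\lfloor (d-2)/2\rfloor$ in transitive partially hyperbolic sets, and gave a second construction in~\cite{BR21}. Asaoka~\cite{Asa22} then reached the largest codimension $\lfloor d/2\rfloor$. These results concern $n=1$. Tangencies of every order are known to occur \emph{densely} in suitable open sets, for $c=1$ and $c=2$, by the work of Gonchenko, Turaev and Shilnikov~\cite{GTS07}, Mints~\cite{Min24}, and Mints and Turaev~\cite{MT26}. Whether tangencies of high order can be robust is asked in~\cite[Question~2]{MT26}.

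\subsection{Existence of robust tangencies}
The answer involves a sequence of integers. In the free associative algebra $\R\langle X,Y\rangle$ consider the subspaces
$$L_1=\R X+\R Y,\quad L_{k+1}=L_k+[L_k,L_k],\qquad U_1=\R,\quad U_{k+1}=(\R+L_{k+1})\,U_k ,$$
where products and brackets of subspaces denote linear spans. Put $c_n=1+\dim U_n$. By Lemma~\ref{l:words}, this sequence is increasing, and
$$c_1=2,\quad c_2=5,\quad c_3=19,\quad c_4=161,\qquad 2^{2^{n-5}}\le c_n\le 2^{2^n}.$$
For $1\le c\le\min\{s,u\}$ define
$$
N(s,u,c)=\begin{cases}
\infty & \text{if } c<\min\{s,u\},\\
\max\{s,u\} & \text{if } c=\min\{s,u\}<\max\{s,u\},\ \text{ or } c=s=u=1,\\
\max\{n: c_n\le c\} & \text{if } c=s=u\ge2 .
\end{cases}
$$

\begin{mainthm}\label{thmA}
Let $1\le c\le\min\{s,u\}$ and let $n$ be an integer with $1\le n\le N(s,u,c)$. On any manifold of dimension $s+u$ there is a $C^\infty$-diffeomorphism with a horseshoe of type $(s,u)$ that has a $C^{n+1}$-robust $(c,n)$-tangency.

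For each small perturbation, the horseshoe and the tangency lie in a common transitive set. If $c<\min\{s,u\}$, this set is partially hyperbolic.
\end{mainthm}

Here partial hyperbolicity refers, as in~\cite{BR17}, to a dominated splitting into three non-trivial bundles, the first contracted and the last expanded. The examples are supported in a ball. For $n=1$ the theorem recovers the existence results of~\cite{BR17} and~\cite{Asa22} quoted above.

\subsection{Optimality}
No other robust homoclinic tangencies exist, even in the $C^\infty$-topology.

\begin{mainthm}\label{thmB}
Let $\Lambda$ be a transitive hyperbolic set of type $(s,u)$ of a $C^\infty$-diffeomorphism $f$, and let $n>N(s,u,c)$. For every $g$ in a residual subset of a $C^\infty$-neighborhood of $f$, the set $\Lambda_g$ has no $(c,n)$-tangency. In particular, a transitive hyperbolic set of type $(s,u)$ cannot have a $C^r$-robust $(c,n)$-tangency for any $n\le r\le\infty$.
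\end{mainthm}

If the type is left free, the two theorems give the optimal dimension.

\begin{maincor}\label{corC}
Let $c\ge2$ and $n\ge1$. A closed manifold of dimension $d$ carries a robust $(c,n)$-tangency if and only if one of the following holds:
\begin{enumerate}[leftmargin=0.8cm]
\item[-] $d\ge 2c+2$;
\item[-] $d=2c+1$ and $n\le c+1$;
\item[-] $d=2c$ and $c\ge c_n$.
\end{enumerate}
\end{maincor}

For instance, a stable and an unstable manifold of the same dimension can robustly share their $2$-jet in ambient dimension $10$, but not in dimension $8$. For $3$-jets the first possible dimension is $38$, and for $4$-jets it is $322$. We make no claim about the optimality of the regularity $C^{n+1}$ in Theorem~\ref{thmA}, and we do not treat heterodimensional tangencies.

\subsection{Structure of the paper}
Section~\ref{s:outline} describes the method and its sources. Section~\ref{s:prel} collects facts on jets and on pairs of vector fields. Section~\ref{s:criteria} reduces both theorems to linear algebra in spaces of jets, and Section~\ref{s:constr} solves the resulting problems. The proofs are assembled in Section~\ref{s:proofs}. The appendix contains the proof of the second criterion.

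\section{Outline of the method}\label{s:outline}

A tangency of order $n$ is a relation between the $n$-jet of an unstable leaf and the $n$-jet of a stable leaf. To make it robust, these jets must vary in enough directions as the leaves vary. Blenders~\cite{BD96} provide such variation. They were lifted to Grassmannian bundles in~\cite{BR17} and to spaces of jets in~\cite{Ber16,BCP17}. We use one for each of the two laminations, an idea of Asaoka~\cite{Asa22}.

Consider a horseshoe with many branches, one strong unstable direction $x_u$ and one strong stable direction $y_s$. Its unstable leaves are graphs $y=h(x)$. A covering property lets us prescribe the Taylor coefficients of $h_1,\dots,h_{s-1}$ that do not involve $x_u$. The same holds for stable leaves. The position of the tangency gives $u$ more parameters. Finally, the Cantor sets in the two strong directions give one more parameter together, although each has dimension less than one. For this last parameter we renormalize the relative position of the laminations, in the spirit of the recurrent compact sets of Moreira and Yoccoz~\cite{MY01}.

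Theorem~\ref{thmB} says that no hyperbolic set does better. We bound the measure of the set of perturbations having a tangency by products of singular values, as in the dimension estimate of Douady and Oesterl\'e~\cite{DO80}. Yomdin's quantitative Sard theorem~\cite{Yom83} handles the nonlinearity, and negative pressure~\cite{BR75} makes the resulting sums tend to zero.

It remains to decide when the available parameters suffice. The delicate case is $c=s=u$. The two strong directions then define vector fields $X,Y$ on the leaf, and the question becomes the formal solvability of a first order linear system in $X$ and $Y$. Its compatibility conditions are indexed by the spaces $U_n$.

\section{Preliminaries: jets and words}\label{s:prel}

Replacing $f$ by $f^{-1}$, we assume from now on that $u\le s$. Points of $\R^d$ are written $(x,y)\in\R^u\times\R^s$, and $e^u\in\R^u$, $e^s\in\R^s$ are the last vectors of the canonical bases.

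\subsection{Jets}
Fix $n\ge1$. Let $J(a,b)$ be the space of polynomial maps $\R^a\to\R^b$ of degree at most $n$, identified with $n$-jets at $0$. Products and compositions are truncated at degree $n$. We write $j_xh$ for the $n$-jet at $0$ of $h(x+\cdot)$, and set
$$J_1=J(u,s),\qquad J_2=J(s,u),\qquad J_0=J(u,u).$$
For $i=1,2$, let $V_i(m,r)\subset J_i$ consist of the maps whose last $m$ components vanish and which do not depend on the last $r$ variables. Put $V_i=V_i(1,1)$.

\begin{defi}
A \emph{transfer operator} on $J_1$ or $J_2$ is a map $T(h)=B\cdot(h\circ\psi)$. A \emph{contact operator} is a map $S:J_1\oplus J_2\to J_0$ of the form
$$S(h,k)=C_1\cdot(h\circ\phi_1)+C_2\cdot(k\circ\phi_2).$$
Here $B,C_1,C_2$ are germs of matrix-valued functions and $\psi,\phi_1,\phi_2$ are germs of maps sending $0$ to $0$, all smooth and of the appropriate sizes.
\end{defi}

If $S$ is a contact operator and $T_1,T_2$ are transfer operators, then $S\circ(T_1\oplus T_2)$ is a contact operator.

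\subsection{Words in two vector fields}
Put $\ell_k=\dim L_k$. The union of the $L_k$ is the free Lie algebra on $X,Y$. Choose a basis $Z_1=X,Z_2=Y,Z_3,\dots$ of it such that $Z_1,\dots,Z_{\ell_k}$ span $L_k$, and put $Z_0=1$. A product of the $Z_i$ is \emph{ordered} if the indices do not increase from left to right. Set
$$\widehat U_k=U_k(\R+L_1)=(\R+L_k)\cdots(\R+L_1),\qquad \widehat U_0=\R .$$

\begin{lem}\label{l:words}
The following hold for all $n\ge1$.
\begin{enumerate}[leftmargin=0.8cm]
\item The products $Z_{i_n}\cdots Z_{i_2}$ with $0\le i_2\le\dots\le i_n$ and $i_k\le\ell_k$ form a basis of $U_n$. The space $\widehat U_n$ is spanned by ordered products of $Z_0,\dots,Z_{\ell_n}$.
\item $L_{n}\subset\widehat U_{n-1}L_1$ and $\widehat U_n=\R+U_nL_1$.
\item $\dim U_{n+1}\ge2\dim U_n+1$, $\ \ell_n\le c_n$, and $2^{2^{n-5}}\le c_n\le 2^{2^n}$.
\end{enumerate}
\end{lem}

\begin{proof}
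(1) The products with $i_k\le\ell_k$ span $U_n$. If $i_{k+1}<i_k$, both indices are at most $\ell_k$, and we may exchange the two factors. Their bracket lies in $L_{k+1}$, so the correction is a combination of products of the same kind with fewer factors different from $1$. Hence the ordered products span. They are independent by the Poincar\'e--Birkhoff--Witt theorem. The same reordering applies to $\widehat U_n$.

(2) The first inclusion follows by induction from $L_{k+1}\subset(\R+L_k)L_k$. Since $\widehat U_{n-1}\subset U_n$, it gives $L_n\subset U_nL_1$. By induction,
$$U_n\subset(\R+L_n)(\R+U_{n-1}L_1)\subset\R+U_nL_1,$$
which proves the second assertion.

(3) The space $U_{n+1}$ contains $\R\oplus XU_n\oplus YU_n$ and $L_{n+1}$, and $\ell_1=c_1$. This gives the first two inequalities. Elements of $U_n$ have degree at most $2^n-2$, which gives the upper bound. If $H\subset L_k$ is a space of dimension $h\ge3$ of homogeneous elements of one degree, then $[H,H]\subset L_{k+1}$ is such a space of dimension $\binom h2\ge h^2/3$. The lower bound follows by starting with the six-dimensional space of Lie elements of degree five, which lies in $L_5$.
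\end{proof}

We have $\ell_2=3$ and $\ell_3=5$. The space $L_4$ adds three, two and one dimensions in degrees four, five and six, so $\ell_4=11$. Counting the products in (1) gives $\dim U_n=1,4,18,160$ for $n=1,2,3,4$.

If $X,Y$ are vector fields near $0\in\R^c$, $c\ge 2$, each element $P$ of the free algebra acts as a differential operator, and defines the functional $\varphi\mapsto(P\varphi)(0)$. We call the pair \emph{free} if $Z_1(0),\dots,Z_c(0)$ are linearly independent. In that case the ordered products of $Z_1,\dots,Z_c$ define linearly independent functionals, because their principal symbols are distinct monomials. The next lemma is proved by adding variables, as in the lifting method of Rothschild and Stein~\cite{RS76}.

\begin{lem}\label{l:free}
Free pairs exist on $\R^c$ for every $c\ge2$.
\end{lem}

\begin{proof}
For $c=2$ take the coordinate fields. Let $X,Y$ be a free pair on $\R^c$, with $\ell_k\le c<\ell_{k+1}$. Some combination $R=Z_{c+1}-\sum_{i\le c}a_iZ_i\in L_{k+1}$ vanishes at $0$ as a vector field. In the free algebra $R=PX+QY$, with $P,Q\in\widehat U_k$ not both zero. By Lemma~\ref{l:words}(1) there are functions $\varphi,\psi$ with $(P\varphi+Q\psi)(0)\ne0$. For the fields $X+\varphi\,\partial_t$ and $Y+\psi\,\partial_t$ on $\R^c\times\R$, the value of $R$ at $0$ is $(P\varphi+Q\psi)(0)\,\partial_t$. So this pair is free.
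\end{proof}

\section{Criteria: presence and absence of robust tangencies}\label{s:criteria}

\subsection{Criterion for the presence of robust tangencies}
Fix $1\le c\le u$. Write $x=(x',x'')\in\R^c\times\R^{u-c}$, split maps $G=(G',G'')$ into $\R^u$ in the same way, and let $G_0(x)=(0,x'')$. If $G\in J_0$ is close to $G_0$ and $G''(0)=0$, the zero set of $G''$ is locally a graph $x''=\varphi(x')$. Let $\Sigma$ be the set of those $G$ for which $G'(x',\varphi(x'))=O(|x'|^{n+1})$. It is a submanifold near $G_0$, with
$$T_{G_0}\Sigma=\{G\in J_0:\ G''(0)=0,\ G'(x',0)\equiv0\}.$$
When $c=u$ we simply have $\Sigma=\{0\}$.

A \emph{transition} is a germ of smooth diffeomorphism $\Theta=(\Theta_1,\Theta_2)$ of $(\R^u\times\R^s,0)$ such that $G=\Theta_1(\cdot,0)$ has $n$-jet $G_0$. To it we attach a contact operator and a subspace of $J_0$:
\begin{gather*}
S_\Theta(h,k)=\partial_y\Theta_1(\cdot,0)\,h-k\circ\Theta_2(\cdot,0),\\
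H_\Theta=T_{G_0}\Sigma+\operatorname{span}\{j_0\partial_1G,\dots,j_0\partial_uG\}+S_\Theta(V_1\oplus V_2).
\end{gather*}

\begin{defi}\label{d:unf}
A transition is \emph{unfolding} if $H_\Theta+\R e^u=J_0$ and $S_\Theta(e^s,e^u)\in H_\Theta$, where $e^s$ and $e^u$ are regarded as constant maps. In particular this holds if $H_\Theta=J_0$.
\end{defi}

\begin{thm}[criterion for robust tangencies]\label{t:yes}
Suppose that an unfolding transition $\Theta$ exists. Then some compactly supported $C^\infty$-diffeomorphism of $\R^d$ has a horseshoe of type $(s,u)$ with a $C^{n+1}$-robust $(c,n)$-tangency. For each small perturbation, the horseshoe and the tangency lie in a transitive set. This set is partially hyperbolic if $u\ge2$ and $\Theta$ is an orthogonal map fixing $e^u$ and $e^s$.
\end{thm}

The proof occupies the rest of this subsection. We use maximum norms. The constants $\varkappa$, $\rho$, $\eps$, $\eta$ are chosen in this order, with $\rho$ large and the others small.

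\subsubsection{The horseshoe}
The spaces $V_i$ are invariant under translation of the variables. By compactness, for small $\varkappa\in(0,1)$ there are finite sets $\mathcal N_i\subset V_i$ whose elements have $C^1$-norm at most $1/4$ on the cube of radius $6$, with the following \emph{covering property}:
\begin{equation}\label{e:cover}
\text{if $|x|\le4$, $v\in V_i$, $|v|\le\varkappa$, then }\ |v-j_xq|<2^{-n-2}\varkappa\ \text{ for some $q\in\mathcal N_i$.}
\end{equation}
A \emph{branch} is a diffeomorphism $(x,y)\mapsto(\bar x,\bar y)$ defined by
\begin{equation}\label{e:branch}
x=A\bar x+q'(y)+\frac{m'}{\rho}e^u,\qquad \bar y=By+q(\bar x)+\frac m\rho e^s,\qquad |\bar x|,|y|\le5,
\end{equation}
where $m,m'\in\mathbb Z$, $A=\diag(\frac12,\dots,\frac12,\rho^{-1}\exp(-\sigma))$ and $B=\diag(\frac12,\dots,\frac12,\rho^{-1})$. We use three kinds of branches:
\begin{enumerate}[leftmargin=0.8cm]
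\item[-] the \emph{linear branch}, for which $q,q',m,m',\sigma$ all vanish;
\item[-] branches of the \emph{first kind}, with $q'=0$, $\sigma=0$ and a label $q\in\mathcal N_1$;
\item[-] branches of the \emph{second kind}, with $q=0$ and a label $(q',\sigma)\in\mathcal N_2\times\{\pm\eps\}$.
\end{enumerate}
Number the labels of each kind by integers $i\in[1,N_0]$, and put $K=200N_0$. For the $i$-th label of the first kind take one branch for each $m=20i+Kl$, $0\le l\le K$. For the $i$-th label of the second kind take one branch for each $m'\equiv20i \pmod{K+1}$ with $|m'|\le2\rho$.

For large $\rho$ these values of $m$ are at most $\rho/2$, and there are fewer than $\rho/40$ branches of each kind. So the remaining integer of each branch can be chosen to be a multiple of $20$ in $[2\rho+20,3\rho]$, different for different branches of the same kind. Then the values of $m$ for any two branches differ by at least $20$, and so do those of $m'$. Hence the domains of the branches are pairwise disjoint, and so are their images. Since $K$ and $K+1$ are coprime, we also have:
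\begin{equation}\label{e:arith}
\parbox{0.85\textwidth}{given a label of each kind, every integer in $[-\rho-1,\rho+1]$ equals $m'_b-m_a$ for branches $a$ of the first kind and $b$ of the second kind with these labels.}
\end{equation}

Put $x^*=4e^u$ and $y^*=4e^s$. The point $(x^*,0)$ lies in no domain of a branch, and $(0,y^*)$ lies in no image. Following $\Theta$ by the reflection $y_1\mapsto-y_1$ does not affect Definition~\ref{d:unf}, so we may assume that $\Theta$ preserves orientation. By the disc theorem~\cite{Pal60}, there is a compactly supported diffeomorphism $f$ of $\R^d$ that extends all the branches and satisfies
$$f(x^*+x,y)=(0,y^*)+\Theta(x,y)\qquad\text{for small $(x,y)$.}$$
In~\eqref{e:branch} the map $(\bar x,y)\mapsto(x,\bar y)$ sends $[-5,5]^d$ into its interior and has Lipschitz constant at most $3/4$. Therefore the maximal invariant set $\Lambda$ in the union of the domains is a horseshoe of type $(s,u)$, conjugate to the full shift on the branches.

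\subsubsection{The dynamics on pairs of jets}
An $n$-jet of a graph $y=h(x)$ is a point of $\R^u\times J_1$. Write it as $(x,\,v_1+t_1e^s+z_1)$, where $v_1\in V_1$, $t_1\in\R$, and $z_1$ is in the span of the remaining monomials. Write a jet of a graph $x=k(y)$ as $(y,\,v_2+t_2e^u+z_2)$ in the same way. A pair of jets then has coordinates
$$(w,t_1,t_2,z),\qquad w=(x,v_1,y,v_2),\quad z=(z_1,z_2).$$
Let $F_g$ be the map induced by $g^{-1}$ on the first jet and by $g$ on the second. Suppose that the first jet is based in the image of a branch $a$ of the first kind, and the second in the domain of a branch $b$ of the second kind. By~\eqref{e:branch}, $F_f$ is given there by
\begin{equation}\label{e:F}
F_{ab}(w,t_1,t_2,z)=\big(\omega(w),\ \rho t_1-m_a,\ \exp(\sigma_b)(\rho t_2-m'_b),\ Dz\big).
\end{equation}
Here $D$ is diagonal with entries at least $2\rho\exp(-\eps)\ge1.9\rho$. The map $\omega$ acts by
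$$(x,v_1)\mapsto\big(Ax+(m_a'/\rho)e^u,\ E(v_1-j_xq_a)\big)$$
and symmetrically on $(y,v_2)$, where $E$ multiplies a monomial of degree $j$ by $2^{j+1}$. The same formulas hold for the linear branch. For large $\rho$ we have $\|D\omega\|\le\rho/4$ on
$$\mathcal W=\{|x|,|y|<4,\ |v_1|,|v_2|<\varkappa\}.$$

Let $I$ be the cube $\{|t|\le 1,\ |z|\le1\}$. A \emph{good disc} is a $C^1$-map $\gamma(t,z)=(w(t,z),t,\tau(t,z),z)$, defined on $I$, such that
$$w\in\mathcal W,\quad|\tau-t|<1,\quad\|Dw\|<\eps,\quad\|\partial_z\tau\|<\eps,\quad|\log\partial_t\tau|<2\eps .$$
Let $\osc\gamma$ be the oscillation of $\log\partial_t\tau$ on $I$. From now on $g$ is $\eta$-close to $f$ in the $C^{n+1}$-topology. Thus $F_g$ is $O(\eta)$-close to $F_f$ in the $C^1$-topology on the bounded sets of jets that we consider.

\begin{lem}\label{l:step}
If $\gamma$ is a good disc with $\osc\gamma\le\eps/2$, there are branches $a,b$ and a good disc $\bar\gamma=F_g\circ\gamma\circ\chi$, where $\chi:I\to I$ is $O(\eta)$-close in $C^1$ to
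$$\chi_{ab}(t,z)=\big((t+m_a)/\rho,\ D^{-1}z\big).$$
\end{lem}

\begin{proof}
Choose $q,q'$ by applying~\eqref{e:cover} to $w(0)$. Choose $\sigma=\pm\eps$ with $\sigma\log\partial_t\tau(0)\le0$. By~\eqref{e:arith} there are branches $a,b$ with these labels such that $|\rho\tau(0)+m_a-m'_b|\le1/2$.

The map $\chi_{ab}$ sends $2I$ into $I$, and $F_{ab}\circ\gamma\circ\chi_{ab}$ is a graph $(\bar w,t,\bar\tau,z)$ over $2I$. By~\eqref{e:F}, $\bar w$ is within $O(\rho\eps)$ of the set $\{|x|,|y|\le7/2,\ |v_i|\le\varkappa/2\}$, and
$$|\bar\tau-t|\le\tfrac12+O(\rho\eps),\quad\|D\bar w\|\le\tfrac14\eps,\quad\|\partial_z\bar\tau\|\le\tfrac23\eps,\quad|\log\partial_t\bar\tau|\le\tfrac32\eps .$$
These bounds also show that the base points of $\gamma(\chi_{ab}(2I))$ lie in the image of $a$ and in the domain of $b$, so that $F_f=F_{ab}$ there. All the inequalities defining a good disc hold with a margin independent of $\gamma$. Since $F_g\circ\gamma\circ\chi_{ab}$ is $O(\eta)$-close in $C^1$ to this graph, the inverse function theorem gives $\chi$ and $\bar\gamma$.
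\end{proof}

To iterate the lemma we need to control the oscillation. The map $F_g$ is only $C^1$. However, $t_1$ and $t_2$ are coordinates of the base points, on which the dynamics is $C^2$.

\begin{lem}\label{l:osc}
Let $\gamma_{j+1}=F_g\circ\gamma_j\circ\chi_j$, $0\le j<k$, be good discs related as in the conclusion of Lemma~\ref{l:step}. If $\gamma_0$ is $\eta$-close in $C^1$ to the flat disc $(0,t,t,z)$, then $\osc\gamma_k=O(\eta)$, uniformly in $k$.
\end{lem}

\begin{proof}
Let $\beta_j:I\to\R^d\times\R^d$ be the pair of base points of $\gamma_j$. Its coordinates are $t_1$, $t_2$ and some of the coordinates of $w$. With $F^0=g^{-1}\times g$ we have $\beta_{j+1}=F^0\circ\beta_j\circ\chi_j$. Up to an error $O(\eta)$ in $C^2$, the map $F^0$ is the product of the two affine maps of $t_1,t_2$ in~\eqref{e:F} and of a map of the other coordinates whose derivative has norm at most $3$.

Put $a_j=\sup\|\partial_z\beta_j\|$, and let $\chi_j^t$ be the first component of $\chi_j$. The $t_1$-component of $\partial_z\beta_{j+1}$ vanishes, so $(\rho+O(\eta))\,\partial_z\chi_j^t=O(\eta a_j)$. The chain rule now gives
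$$a_{j+1}\le\big(\exp(\eps)/1.9+O(\eta)\big)a_j\le\tfrac23a_j .$$
Hence $\sum a_j=O(\eta)$.

Write $\partial_t\beta_j=(\nu_j^1,\theta_j\nu_j^2)$, where the $t_i$-component of $\nu_j^i$ is $1$. Then $\theta_j=\partial_t\tau_j$. Put $\nu_j=(\nu^1_j,\nu^2_j)$. Up to $O(a_j)$, the vector $\partial_t\beta_{j+1}$ is a multiple of $(DF^0\,\partial_t\beta_j)\circ\chi_j$. Since $F^0$ is a product, normalizing each factor gives
\begin{align*}
\nu_{j+1}&=\mathcal P_j(\beta_j,\nu_j)\circ\chi_j+O(a_j),\\
\log\theta_{j+1}&=\big(\log\theta_j+\sigma_j+\varphi_j(\beta_j,\nu_j)\big)\circ\chi_j+O(a_j).
\end{align*}
Here $\mathcal P_j$ is uniformly Lipschitz, with constant at most $1/2$ in $\nu$. The function $\varphi_j$ vanishes when $g=f$, and so has Lipschitz constant $O(\eta)$.

Take $p_k,p'_k\in I$ and define $p_j=\chi_j(p_{j+1})$, $p'_j=\chi_j(p'_{j+1})$. Then $|p_j-p_j'|=O(2^{j-k})$. The numbers $b_j=|\nu_j(p_j)-\nu_j(p'_j)|$ satisfy $b_{j+1}\le b_j/2+O(2^{j-k}+a_j)$, so $\sum b_j=O(1)$. Therefore
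$$|\log\theta_k(p_k)-\log\theta_k(p_k')|\le O(\eta)+\sum_{j<k}O\big(\eta2^{j-k}+\eta b_j+a_j\big)=O(\eta).\qedhere$$
\end{proof}

Fix $\eta$ so small that this bound is less than $\eps/2$. Starting from a disc $\gamma_0$ as in Lemma~\ref{l:osc}, we can then apply Lemma~\ref{l:step} indefinitely. The nested sets $\chi_0\circ\dots\circ\chi_k(I)$ shrink to a point. We obtain $\mathbf p\in\gamma_0(I)$ with $F_g^k(\mathbf p)\in\gamma_k(I)$ for all $k$.

\begin{lem}\label{l:leaves}
The pair $\mathbf p$ consists of a jet of an unstable manifold and a jet of a stable manifold of points of $\Lambda_g$.
\end{lem}

\begin{proof}
The backward orbit of the base point of the first jet follows branches of the first kind, so it lies in local unstable manifolds of $\Lambda_g$. Along this orbit we have two invariant sequences of jets: those of the unstable manifolds, and the iterates of the given jet. Both are bounded independently of $g$. By~\eqref{e:F}, a branch of the first kind contracts the jets with a given base point by a factor at most $1/2$. For small $\eta$, $g$ also contracts them uniformly on the bounded set concerned. So the two sequences coincide. The argument for the second jet is symmetric.
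\end{proof}

\subsubsection{Proof of Theorem~\ref{t:yes}}
Write $g=(g_1,g_2)$. Let $\mathbf o$ be the pair formed by the zero jet at $x^*$ and the zero jet at $y^*$. Let $\mathcal Z_g$ be the set of pairs $((x,h),(y,k))$ near $\mathbf o$ such that
\begin{equation}\label{e:Z}
y=g_2(x,h(0)),\qquad j_0\Big[\xi\mapsto g_1(x+\xi,h(\xi))-k\big(g_2(x+\xi,h(\xi))-y\big)\Big]\in\Sigma .
\end{equation}
If two graphs have such a pair of jets, then the image of the first under $g$ has a $(c,n)$-tangency with the second.

For $g=f$, the derivative at $\mathbf o$ of the jet in~\eqref{e:Z} is $\sum_i\dot x_i\,j_0\partial_iG+S_\Theta(\dot h,\dot k)$. It does not involve $\dot y$, which can be used to solve the first equation. Since $S_\Theta(0,e^u)=-e^u$, the first condition in Definition~\ref{d:unf} says that the equations~\eqref{e:Z} are submersive in the variables $(w,t_2)$. So $\mathcal Z_f$ is a manifold that projects submersively to the $(t_1,z)$-space. By the second condition, it has a tangent vector at $\mathbf o$ with $\dot t_1=\dot t_2=1$ and $\dot z=0$. Hence $\mathcal Z_f$ contains a smooth local graph $(w(t,z),t,\tau(t,z),z)$ through $\mathbf o$ with $\partial_t\tau(0)=1$.

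Iterate this graph by $F_f$ along the linear branch. By~\eqref{e:F}, the part of the $k$-th iterate over $I$ converges in $C^1$ to the flat disc. Fix an iterate for which the distance is less than $\eta/2$. The equations~\eqref{e:Z} vary continuously in $C^1$ when $g$ varies in $C^{n+1}$. So for all $g$ close enough to $f$, the same iterate of $\mathcal Z_g$ contains a disc $\gamma_0$ at distance less than $\eta$ from the flat disc. Lemma~\ref{l:leaves} then gives a $(c,n)$-tangency $Y$ of $\Lambda_g$.

To find the transitive set, replace $\Sigma$ by $\Sigma+\lambda\,\mathrm{id}$ in~\eqref{e:Z}, with $\lambda>0$ small. The jets in this set vanish at $0$ and have invertible linear part, so they describe transverse intersections. Given $k$, if $\lambda$ is small enough, the first $k$ pairs of branches used for $\gamma_0$ also produce good discs from the new initial disc, because goodness is an open condition. We continue by Lemmas~\ref{l:step} and~\ref{l:osc}. This yields transverse homoclinic points $Y_k\to Y$ of $\Lambda_g$.

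Their orbits lie in a small neighborhood $\mathcal O$ of the union of $(x^*,0)$ and the domains of the branches. By Smale's homoclinic theorem there are horseshoes $\Lambda_g\subset\Lambda_1\subset\Lambda_2\subset\cdots$ in $\mathcal O$ with $Y_k\in\Lambda_k$. The closure of their union is transitive and contains $Y$.

Finally, suppose that $u\ge2$ and that $\Theta$ is orthogonal and fixes $e^u,e^s$. The branches and the transition then preserve the splitting $\R e^s\oplus E^c\oplus\R e^u$, where $E^c$ is spanned by the other coordinates. The branches have rates close to $\rho^{-1}$ and $\rho$ on the extreme bundles, and rates between $1/3$ and $3$ on $E^c$. The transition is never applied twice in a row. So the maximal invariant set in $\overline{\mathcal O}$ is partially hyperbolic for $f$, and hence for $g$. \qed

\subsection{Criterion for the absence of robust tangencies}
For $c=u$, an unfolding transition requires $S_\Theta(V_1\oplus V_2)$ to have codimension at most $u+1$ in $J_0$. The following conditions strengthen the negation of this inequality, so as to take account of hyperbolic sets with several strong directions.
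\begin{enumerate}[label=(O\arabic*),leftmargin=1.1cm,itemsep=0.1cm]
\item\label{O1} For every contact operator $S$ and all $m_1,r_1,m_2\ge1$,
$$\codim S\big(V_1(m_1,r_1)\oplus V_2(m_2,0)\big)\ge u+\max\{m_1,r_1\}+m_2 .$$
\item\label{O2} For every contact operator $S$ and all $m_1,r_1,m_2,r_2\ge1$,
$$\codim S\big(V_1(m_1,r_1)\oplus V_2(m_2,r_2)\big)\ge u+\max\{m_1,r_1\}+\max\{m_2,r_2\}.$$
\end{enumerate}
It is understood that $m_1,r_2\le s$ and $r_1,m_2\le u$.

\begin{thm}[criterion for the absence of tangencies]\label{t:no}
Assume \ref{O1} or \ref{O2}. Let $\Lambda$ be a transitive hyperbolic set of type $(s,u)$ of a $C^\infty$-diffeomorphism $f$. Then $\Lambda_g$ has no $(u,n)$-tangency for $C^\infty$-generic $g$ near $f$.
\end{thm}

The proof is given in Appendix~\ref{s:app}.

\section{Constructions: transitions and obstructions}\label{s:constr}

\subsection{Codimension smaller than both indices}

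\begin{prop}\label{p:small}
If $c<u$, then for every $n$ there is an orthogonal unfolding transition fixing $e^u$ and $e^s$.
\end{prop}

\begin{proof}
Let $\Theta$ send $(x_i,y_i)$ to $(y_i,-x_i)$ for $i\le c$ and fix the other coordinates. Then $S_\Theta(h,0)=(h_1,\dots,h_c,0)$. As $c<u\le s$, the space $S_\Theta(V_1\oplus0)$ contains all the jets $(G'(x'),0)$. The derivatives $\partial_iG_0$, $i>c$, give the constant jets with $G'=0$. Together with $T_{G_0}\Sigma$ these span $J_0$.
\end{proof}

\subsection{Codimension equal to the smaller index}

\begin{prop}\label{p:mid}
Let $c=u$, and suppose that $u<s$ or $u=s=1$. If $n\le s$, there is an unfolding transition. If $n>s$, then \ref{O1} holds.
\end{prop}

\begin{proof}
Let $n\le s$. Write $\hat x=(x_1,\dots,x_{u-1})$ and use Euclidean norms. Put $b_1=1+x_u^{n-1}$ and $b_j=x_u^{j-1}$ for $j\ge2$. The formulas
$$\Theta_1=\Big(y_1,\dots,y_{u-1},\ y_s+\sum_{j=1}^{n-1}b_jy_j+x_u^{n-1}|x|^2\Big),\qquad\Theta_2=(x,y_u,\dots,y_{s-1})$$
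define a transition with $S_\Theta(e^s,e^u)=0$. The space $S_\Theta(0\oplus V_2)$ consists of all the jets with zero last component. So we only need to consider the last component.

There $V_1$ contributes the functions $\sum_{j<n}b_ja_j(\hat x)$. Modulo these, $J(u,1)$ is spanned by $x_u^{n-1}$ and the $x_ix_u^{n-1}$, $i\le u$, and the constant $1$ is congruent to $\pm x_u^{n-1}$. The partial derivatives of $x_u^{n-1}|x|^2$ are
$$2x_ix_u^{n-1}\quad(i<u)\qquad\text{and}\qquad(n+1)x_u^n+(n-1)x_u^{n-2}|\hat x|^2 .$$
For $n\ge 2$, $x_u^{n-2}|\hat x|^2$ is the $n$-jet of $b_{n-1}|\hat x|^2$. Hence $H_\Theta+\R e^u=J_0$.

Now let $n>s$. The rank is lower semicontinuous, so it suffices to prove \ref{O1} for a dense set of contact operators. We may thus assume that $C_2(0)$ and $D\phi_1(0)$ are invertible. After an automorphism of $J_0$, both $C_2$ and $\phi_1$ are the identity.

Let $R$ be the quotient of the algebra $J(u,1)$ by the ideal $(x_1,\dots,x_{u-1})^2$. It has dimension $un+1$, and the functions of $\hat x$ span a subspace of dimension $u$. Project $J_0$ onto $R^{m_2}$ by taking the last $m_2$ components. This annihilates the image of $V_2(m_2,0)$, and sends the image of $V_1(m_1,r_1)$ to a space of dimension at most $(s-m_1)u$. The codimension is therefore at least
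$$m_2(un+1)-(s-m_1)u\ \ge\ u+m_1u+m_2 .$$
Since $r_1\le u$, we have $m_1u\ge\max\{m_1,r_1\}$.
\end{proof}

\subsection{Codimension equal to half of the dimension}
In this subsection $c=s=u\ge2$.

\begin{prop}\label{p:topno}
If $c<c_n$, then \ref{O2} holds.
\end{prop}

\begin{proof}
As before, we may assume that $\phi_1$ is the identity and $\phi_2$ is a local diffeomorphism. Put $X_i=\partial_{c+1-i}$ and $Y_i=\phi_2^*\partial_{c+1-i}$. Freeness of the pair $(X,Y)=(X_1,Y_1)$ is the non-vanishing of a rational function of a finite jet of $\phi_2$. This function is not identically zero, by Lemma~\ref{l:free} and the flow box theorem. So we may also assume that the pair is free.

Let $e$ be the dimension of the space of functionals defined by $U_n$. If $\ell_n\le c$, then $e=c_n-1$ by Lemma~\ref{l:words}(1). Otherwise $n\ge 2$, and $U_n$ contains $Z_1,\dots,Z_c$. In both cases $e\ge c$.

Let $W$ be the space of functionals on $J(c,1)$ spanned by those defined by $\widehat U_n$, by $X_2,\dots,X_{r_1}$ and by $Y_2,\dots,Y_{r_2}$. Put $r=r_1+r_2-2$. By Lemma~\ref{l:words}(2),
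$$\omega:=\dim W\le2e+1+r .$$
Deleting factors from a product in $(\R+L_n)\cdots(\R+L_1)$ gives a product of the same kind. So, by the Leibniz rule, the annihilator of $W$ is an ideal. Let $R$ be the quotient algebra, which has dimension $\omega$.

Consider the functions killed by $X_1,\dots,X_{r_1}$. They are annihilated by the functionals defined by $U_nX_1$ and by $X_2,\dots,X_{r_1}$. These functionals span a subspace of $W$ of dimension $e+r_1-1$. Indeed, $X_1$ is surjective on germs, and $X_2,\dots,X_{r_1}$ give independent functionals on its kernel. Hence these functions span a subspace of $R$ of dimension at most $k_1=\omega-e-r_1+1$. The same holds for the $Y_i$, with $k_2=\omega-e-r_2+1$. The constant functions show that $k_1,k_2\ge1$.

The matrices $C_1,C_2$ act on $R^c$. Projecting $J_0$ onto $R^c$, we see that the codimension in \ref{O2} is at least
\begin{align*}
c\omega-(c-m_1)k_1-(c-m_2)k_2&\ge c\omega-(c-1)(k_1+k_2)+m_1+m_2-2\\
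&=(c-1)(2e+r)-(c-2)\omega+m_1+m_2-2\\
&\ge 2e-c+r+m_1+m_2\\
&\ge c+(m_1+r_1-1)+(m_2+r_2-1).
\end{align*}
This implies \ref{O2}.
\end{proof}

We now show that this obstruction is the only one.

\begin{prop}\label{p:topyes}
If $c\ge c_n$, there is an unfolding transition.
\end{prop}

\begin{proof}
Take a free pair $X,Y$ on $\R^c$, in coordinates where $X=\partial_c$. Given smooth germs $\xi,\xi':\R^c\to\R^{c-2}$ and $\zeta=(P,Q)\in U_n^2=U_n\oplus U_n$, put
$$\bar\zeta=P\xi+Q\xi',\qquad\lambda(\zeta)=\bar\zeta(0)\in\R^{c-2}.$$
Since $\ell_n\le c$, the space $U_n$ injects into the functionals. So every linear map $\lambda:U_n^2\to\R^{c-2}$ arises from some $\xi,\xi'$. For $n\ge2$ we have $2\dim U_{n-1}\le c_n-2\le c-2$. We can therefore choose $\lambda$ of maximal rank and, if $n\ge2$, injective on $U_{n-1}^2$. Then
\begin{equation}\label{e:ker}
\dim\ker\lambda=\max\{0,\,2c_n-c\}\le c .
\end{equation}

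Split the target as $\R^c=\R\times\R^{c-2}\times\R$. Let $V',V''\subset J_0$ be the spaces of jets of the maps
\begin{align*}
V':&\quad(a,w,0)\quad\text{with}\quad Xw=0,\quad Xa=\xi\cdot w,\\
V'':&\quad(0,w,a)\quad\text{with}\quad Yw=0,\quad Ya=\xi'\cdot w .
\end{align*}
If $X\Xi=\xi$, the equations for $V'$ say that $X$ kills $w$ and $a-\Xi\cdot w$. Thus $V'=C'\cdot V_1$ for an invertible matrix function $C'$. In the same way $V''=\{C''\cdot(k\circ\phi):k\in V_2\}$, where $C''$ is invertible and $\phi$ is a local diffeomorphism sending $Y$ to $\partial_c$. These descriptions also show that a map which solves one of the two systems up to $O(|x|^p)$ is within $O(|x|^{p+1})$ of an exact solution.

Given $F=(F_1,F_2,F_3)\in J_0$, write $F=(F_1,w,0)+(0,F_2-w,F_3)$. We see that $F\in V'+V''+O(|x|^{p+1})$ provided that some $w$ solves, up to $O(|x|^p)$, the system
\begin{equation}\label{e:sys}
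Xw=0,\qquad Yw=YF_2,\qquad\xi\cdot w=XF_1,\qquad\xi'\cdot w=\xi'\cdot F_2-YF_3 .
\end{equation}

To prolong this system, work on $\R^c\times\R^{c-2}$ with coordinates $(x,w)$. Let the free algebra act through $\tilde X=X$ and $\tilde Y=Y+(YF_2)\cdot\partial_w$. A Lie element $Z$ then acts as a vector field $\tilde Z=Z+b_Z(x)\cdot\partial_w$. For $\zeta=(P,Q)$ we have
$$\tilde P(\xi\cdot w-XF_1)+\tilde Q(\xi'\cdot w-\xi'\cdot F_2+YF_3)=\bar\zeta(x)\cdot w-b_\zeta(x).$$
The functions $b_Z$ and $b_\zeta$ depend linearly on $F$. For a function $w(x)$ define the errors $E_Z=Zw-b_Z$ and $E_\zeta=\bar\zeta\cdot w-b_\zeta$. Those with $Z\in L_1$ and $\zeta\in U_1^2$ are the errors in~\eqref{e:sys}. The chain rule gives
\begin{equation}\label{e:comp}
ZE_{Z'}-Z'E_Z=E_{[Z,Z']},\qquad ZE_\zeta=E_{Z\zeta}+\bar\zeta\cdot E_Z .
\end{equation}

\begin{claim}
Let $1\le p\le n$. If $b_\zeta(0)=0$ for all $\zeta\in U_p^2\cap\ker\lambda$, then \eqref{e:sys} has a solution up to $O(|x|^p)$.
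\end{claim}

\begin{proof}
By descending induction on $k=p,\dots,1$, we find $w$ such that $E_Z$ and $E_\zeta$ are $O(|x|^{p+1-k})$ for all $Z\in L_k$ and $\zeta\in U_k^2$. For $k=p$, the hypothesis lets us choose $w(0)$ so that all the $E_\zeta(0)$ vanish. Since $Z\mapsto Z(0)$ is injective on $L_p$, we can choose $Dw(0)$ so that all the $E_Z(0)$ vanish.

Assume the assertion for some $k\ge2$. Put $m=p+1-k$, and denote homogeneous parts of degree $m$ by a superscript. For $\zeta\in U_{k-1}^2$ and $Z\in L_k$ we have $Z\zeta\in U_k^2$. The second identity in~\eqref{e:comp} then gives $\partial_{Z(0)}E_\zeta^m=0$. Since $\lambda$ is injective on $U_{k-1}^2$, there is a map $w_m$, whose components are linear combinations of these $E^m_\zeta$, such that $\lambda(\zeta)\cdot w_m=-E_\zeta^m$ on $U_{k-1}^2$. Add $w_m$ to $w$. Now $E_\zeta=O(|x|^{m+1})$ for $\zeta\in U_{k-1}^2$. We still have $E_Z=O(|x|^m)$ for $Z\in L_k$, because $\partial_{Z(0)}w_m=0$.

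For $Z,Z'\in L_{k-1}$, the first identity in~\eqref{e:comp} gives $\partial_{Z(0)}E^m_{Z'}=\partial_{Z'(0)}E^m_Z$. By the Poincar\'e lemma with parameters, there is a homogeneous $w_{m+1}$ of degree $m+1$ with $\partial_{Z(0)}w_{m+1}=-E_Z^m$ for all $Z\in L_{k-1}$. Adding it to $w$ gives the assertion for $k-1$.
\end{proof}

By the claim with $p=n$ and by~\eqref{e:ker}, the quotient $J_0/(V'+V'')$ has dimension $k\le c$. By the claim with $p=n-1$, it is spanned by homogeneous maps of degree $n$; for $n=1$ no equation has to be solved. It is therefore spanned by the maps $\alpha(x)^nv$, where $\alpha$ is a linear form and $v\in\R^c$.

For a generic choice of $k$ pairs $(\alpha_i,v_i)$, the maps $\alpha_i^nv_i$ form a basis of the quotient and the $\alpha_i$ are linearly independent. The partial derivatives of $\Gamma=\sum_i\alpha_i^{n+1}v_i$ then span the quotient. Define
$$\Theta(x,y)=\Big(C''(x)^{-1}\big(C'(x)y+\Gamma(x)\big),\ \phi(x)\Big).$$
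This is a transition, and $C''\cdot H_\Theta=V'+V''+\operatorname{span}\{\partial_i\Gamma\}=J_0$.
\end{proof}

\section{Realizations: Proofs of Theorems~\ref{thmA} and~\ref{thmB} and Corollary~\ref{corC}}\label{s:proofs}

Recall that we may assume $u\le s$.

\begin{proof}[Proof of Theorem~\ref{thmA}]
If $n\le N(s,u,c)$, one of Propositions~\ref{p:small}, \ref{p:mid} and~\ref{p:topyes} provides an unfolding transition. Place the diffeomorphism given by Theorem~\ref{t:yes} in a chart and extend it by the identity. When $c<u$, the transition of Proposition~\ref{p:small} also gives the partial hyperbolicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
If $n>N(s,u,c)$, then $c=u$. Either \ref{O1} holds by Proposition~\ref{p:mid}, or \ref{O2} holds by Proposition~\ref{p:topno}. Theorem~\ref{t:no} gives the first assertion. The second follows because every non-empty $C^r$-open set of diffeomorphisms contains a non-empty $C^\infty$-open set of smooth ones.
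\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
Necessarily $d\ge2c$. If $d\ge2c+2$, take $u=c+1$. If $d=2c+1$ or $d=2c$, the only possible types with $u\le s$ are $(c+1,c)$ and $(c,c)$. Now apply the two theorems.
\end{proof}

\appendix
\section{Proof of the criterion for the absence of tangencies}\label{s:app}

We assume \ref{O1} or \ref{O2} throughout. Put $p=\dim J_0-u$.

\subsection{Main lemma}
Let $\mathcal E$ be the linear span of the exterior powers $\wedge^pS$ of all the contact operators. It is finite dimensional. A pair of transfer operators $T=T_1\oplus T_2$ acts on $\mathcal E$ by $\Omega\mapsto\Omega\circ\wedge^pT$. Let $\|T\|_{\mathcal E}$ be the norm of this action. It is continuous and submultiplicative in $T$.

Call a transfer operator \emph{linear} if it has the form $h\mapsto B\cdot(h\circ A)$, where $A,B$ are constant invertible matrices of Euclidean norm at most one. Its \emph{scale} and \emph{weight} are
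$$\delta=\max\{\|A^{-1}\|^{-1},\|B^{-1}\|^{-1}\},\qquad\mathsf w=\max\{|\det A|,|\det B|\}.$$
There is one exception: under \ref{O1}, for operators on $J_2$ we set $\delta=\|B^{-1}\|^{-1}$ and $\mathsf w=|\det B|$.

\begin{lem}\label{l:main}
For each $K\ge1$ there is $C_*\ge1$ such that
$$\|T_1\oplus T_2\|_{\mathcal E}\le C_*\,\mathsf w(T_1)\,\mathsf w(T_2)$$
for all linear $T_1,T_2$ with $K^{-1}\le\delta(T_1)/\delta(T_2)\le K$.
\end{lem}

\begin{proof}
Orthogonal matrices act on $\mathcal E$ with bounded norm. So we may assume that the matrices $A_i,B_i$ of $T_i$ are diagonal, with non-increasing positive entries. Since finitely many $\wedge^pS$ span $\mathcal E$, it suffices to bound $\|\wedge^p(ST)\|$ for one fixed $S$.

Let $\delta=\max_i\delta(T_i)$. For $\theta\in[\delta,1]$, let $m_i(\theta)$ and $r_i(\theta)$ be the numbers of diagonal entries of $B_i$ and $A_i$ that are at most $\theta$. Under \ref{O1}, set $r_2=0$ instead. Apart from this exception, all these numbers are positive. Put $\nu_i=\max\{m_i,r_i\}$.

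The operator $T_i$ multiplies each monomial outside $V_i(m_i,r_i)$ by at most $\theta$. By hypothesis, $ST$ is therefore within $C\theta$ of an operator of rank at most $p-\nu_1(\theta)-\nu_2(\theta)$. So at least $\nu_1(\theta)+\nu_2(\theta)$ of its $p$ largest singular values are at most $C\theta$. All of them are at most $C$. Integration gives
$$\log\|\wedge^p(ST)\|\le p\log C-\int_\delta^1\big(\nu_1(\theta)+\nu_2(\theta)\big)\frac{d\theta}\theta .$$
In the integral of $\nu_i$ we may replace $\delta$ by $\delta(T_i)$, at a cost of at most $s\log K$. If $\delta(T_i)$ is the least entry of $B_i$, then $\int_{\delta(T_i)}^1m_i\,d\theta/\theta=-\log\det B_i$. If it is the least entry of $A_i$, the same holds with $r_i$ and $A_i$. In both cases the integral of $\nu_i$ is at least $-\log\mathsf w(T_i)$.
\end{proof}

\subsection{Volume and pressure}
The first lemma is a special case of Yomdin's theorem~\cite{Yom83,YC04}. We recall its proof.

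\begin{lem}\label{l:sard}
Given $\kappa<1$ and integers $a,b$, there is $r$ with the following property. Let $\Phi$ map a box in $\R^a$ to $\R^b$, with $\|\Phi\|_{C^r}\le K$ and $\|\wedge^bD\Phi\|\le\gamma$. Then the image of $\Phi$ has measure at most $C\gamma^\kappa$, where $C$ is independent of $\Phi$ and $\gamma$.
\end{lem}

\begin{proof}
We may assume $0<\gamma\le1$. Divide the box into $O(\gamma^{-a/(r-1)})$ boxes of size at most $\gamma^{1/(r-1)}$. On each of them, $\Phi$ is $C\gamma$-close in $C^1$ to a polynomial $P$ of degree less than $r$. Its image is thus contained in that of $\tilde P(x,v)=P(x)+C\gamma v$, $|v|\le1$, and $\|\wedge^bD\tilde P\|=O(\gamma)$.

By semialgebraic choice, $\tilde P$ maps some semialgebraic subset of bounded complexity bijectively onto its image. This subset has dimension at most $b$, and bounded $b$-volume by the Cauchy--Crofton formula. By the area formula, the image of $\tilde P$ has measure $O(\gamma)$. It remains to take $a/(r-1)\le1-\kappa$.
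\end{proof}

The second lemma is due to Bowen and Ruelle~\cite{BR75} when $\Lambda$ is locally maximal.

\begin{lem}\label{l:press}
If a transitive hyperbolic set $\Lambda$ of a smooth diffeomorphism has a homoclinic tangency, then $-\log|\det Df|_{E^u}|$ and $\log|\det Df|_{E^s}|$ have negative pressure on $\Lambda$.
\end{lem}

\begin{proof}
Suppose that the first pressure is non-negative. By expansiveness there is an ergodic equilibrium state, and it realizes equality in Ruelle's inequality. By~\cite{LY85} its conditional measures on unstable manifolds have positive densities. Its support is then a hyperbolic set saturated by unstable manifolds, and so attracts a neighborhood of itself. By transitivity the support is $\Lambda$. Thus every homoclinic point belongs to $\Lambda$ and is transverse, a contradiction. For the second pressure use $f^{-1}$.
\end{proof}

\subsection{Perturbations with a tangency have measure zero}
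Fix a chart of $\M$ with coordinates $(x,y',y'')\in\R^u\times\R^{s-u}\times\R^u$. Call $v\in J_0$ \emph{exceptional} for $\Lambda$ if there are a piece of unstable manifold $(y',y'')=(h'(x),h''(x))$, a piece of stable manifold $y''=k(x,y')$, both of points of $\Lambda$, and a point $x$, such that
\begin{equation}\label{e:exc}
j_xv=j_x\big[k(\cdot,h'(\cdot))-h''\big].
\end{equation}

\begin{prop}\label{p:null}
If both pressures in Lemma~\ref{l:press} are negative, the exceptional polynomials form a set of Lebesgue measure zero.
\end{prop}

\begin{proof}
\emph{Step 1: blocks.} Use an adapted norm, and orthonormal bases of $E^u$ and $E^s$. For $P\in\Lambda$ and $t\ge1$, let $T_1(P,t)$ be the linear operator on $J_1$ with
$$A=Df^{-t}|_{E^u_P},\qquad B=Df^t|_{E^s_{f^{-t}P}} .$$
Define $T_2(Q,t)$ on $J_2$ in the same way, using $f^{-1}$. We describe the construction for backward orbits; forward orbits are treated symmetrically.

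Fix a small $\eps_0>0$, and let $\mathcal S_t\subset\Lambda$ be a maximal $(t,\eps_0)$-separated set for $f^{-1}$. By continuity of the pressure there are $\kappa\in(0,1)$ and $\beta>0$ such that
$$\sum_{P\in\mathcal S_t}\mathsf w(T_1(P,t))^\kappa\le C\exp(-\beta t).$$
By bounded distortion, the weights of two orbit segments that stay $\eps_0$-close have bounded ratio.

The scale of $T_1(P,t)$ tends to zero uniformly, and decreases by at most a fixed factor $K$ at each step. Let $C_*$ be given by Lemma~\ref{l:main}. For small $\delta_0$, cut each backward orbit into consecutive \emph{blocks}, ending a block as soon as its own scale is less than $\delta_0$. All blocks have scale in $[\delta_0/K,\delta_0)$ and bounded length. Their least length $t_0$ tends to infinity as $\delta_0\to0$.

Fix a finite partition of $\Lambda$, to be specified below. Given $l\ge1$, divide $\Lambda$ into classes according to the following data: the lengths $t$ of the first $l$ blocks, a point of $\mathcal S_t$ shadowing each of them, and the elements of the partition containing the two endpoints of the whole segment. Let $W(P)$ be the product of the numbers $2C_*\mathsf w$ over these $l$ blocks. For any choice of one point $P$ in each class,
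\begin{equation}\label{e:sum}
\sum_P W(P)^\kappa\le C'\Big(\sum_{t\ge t_0}C''\exp(-\beta t)\Big)^l\le C'2^{-l}.
\end{equation}
Only $C'$ depends on the partition, and $C''$ does not depend on $\delta_0$. We fix $\delta_0$ so that the last inequality holds.

\smallskip
\emph{Step 2: families of graphs.} Let $r$ be given by Lemma~\ref{l:sard} for maps from $\R^u\times J_1\times J_2$ to $J_0$. At the points of $\Lambda$ use exponential charts, rescaled by a small factor $\varrho$. As $\varrho\to0$, the map $f$ in these charts tends to its linear part in $C^{r+n+1}$ on bounded sets.

The graph transform of the linear part is $h\mapsto B\cdot(h\circ A)$. It contracts all derivatives, also for families of graphs depending on a parameter. So for small $\varrho$, the graph transform of $f$ preserves a fixed $C^{r+n+1}$-ball of such families over the unit ball of $\R^u$.

Fix a small cube $\mathbb B_1\subset J_1$ centered at $0$. Let $P$ represent a class, with blocks of total length $t$. For $q\in\mathbb B_1$, place the graph of $q$ in the chart at $f^{-t}P$, and let $h_q$ be its $t$-th graph transform, in the chart at $P$. The maps $(x,q)\mapsto h_q(x)$ are uniformly bounded in $C^{r+n+1}$. We need two further properties.

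First, suppose that a diffeomorphism $(F_1,F_2)$ sends a family of graphs $h$ to a family of graphs $\bar h$. Differentiating $\bar h(F_1(x,h))=F_2(x,h)$ with respect to the parameter gives
\begin{equation}\label{e:var}
\dot{\bar h}\big(F_1(x,h)\big)=\big(\partial_yF_2-D\bar h\,\partial_yF_1\big)\,\dot h(x).
\end{equation}
So variations of jets are related by a transfer operator. Up to a bounded translation of the variable, $\partial_q(j_xh_q)$ is therefore a product of $l$ transfer operators, one for each block. As $\varrho\to0$, each factor tends uniformly to the linear operator of its block.

Now take representatives $P$ and $Q$ of a backward and a forward class, and pair their $i$-th blocks for each $i$. By Lemma~\ref{l:main}, continuity and submultiplicativity, for small $\varrho$ the two products $T_1,T_2$ satisfy
\begin{equation}\label{e:prod}
\|T_1\oplus T_2\|_{\mathcal E}\le W(P)W(Q).
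\end{equation}

Second, let $P'$ belong to the class of $P$. Their orbit segments stay $2\eps_0$-close. By hyperbolicity, their distance is then bounded by a constant times the distance at the endpoints. Take the partition much finer than $\varrho$. The local unstable manifold of $f^{-t}P'$ is then a graph of small $C^n$-norm in the chart at $f^{-t}P$, so its Taylor polynomials belong to $\mathbb B_1$. Its $t$-th transform is the local unstable manifold of $P'$. Hence every $n$-jet of the latter is a jet of some $h_q$.

\smallskip
\emph{Step 3: the estimate.} The two pieces in~\eqref{e:exc}, near the relevant points, are images under $f^m$ and $f^{-m}$ of small pieces of the local invariant manifolds of two points of $\Lambda$. For large $m$ these lie well inside the rescaled charts. By a countable covering argument we may fix $m$, restrict the two points to small open subsets of $\Lambda$, and restrict $x$ to a small cube $\mathbb B_0$. We choose the representatives $P,Q$ in these open subsets.

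For large $l$, all the graphs $h_q$ are $C^1$-close to the local unstable manifold of $P$. Their images under $f^m$ thus contain graphs $(h'_q,h''_q)$ over a fixed neighborhood of $\mathbb B_0$. On the stable side we obtain graphs $k_{q'}$, $q'\in\mathbb B_2$, in the same way. Let $\Phi_{PQ}(x,q,q')$ be the polynomial $v$ determined by~\eqref{e:exc} for these graphs. By Step 2, the images of the maps $\Phi_{PQ}$ cover the exceptional polynomials under consideration.

These maps are bounded in $C^r$ independently of $l,P,Q$. By~\eqref{e:var}, up to bounded translations of the variables, the derivative of $\Phi_{PQ}$ in $(q,q')$ is $S\circ(T_1\oplus T_2)$, where $S$ is a contact operator of bounded norm. Since $x$ has only $u$ coordinates, each maximal minor of $D\Phi_{PQ}$ contains at least $p$ columns of this partial derivative. So~\eqref{e:prod} gives
$$\|\wedge^{p+u}D\Phi_{PQ}\|\le C\,W(P)W(Q).$$
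By Lemma~\ref{l:sard} and~\eqref{e:sum}, the union of the images has measure $O(4^{-l})$. Let $l\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:no}}
Let $\mathscr U$ be an open $C^\infty$-neighborhood of $f$ in which the continuation is defined. Consider a chart as above, containing the closed ball of radius $3$, and write $\mathbf B_a$ for its open ball of radius $a$. Given $m\ge1$, let $\mathscr K$ be the set of $g\in\mathscr U$ having a $(u,n)$-tangency $Y\in W^u(P)\cap W^s(Q)$, $P,Q\in\Lambda_g$, such that:
\begin{enumerate}[leftmargin=0.8cm]
\item[-] $Y\in\overline{\mathbf B}_1$, while $\Lambda_g$ and the other points of the orbit of $Y$ avoid $\mathbf B_3$;
\item[-] $g^{-m}Y$ and $g^mY$ lie, respectively, in the closed local unstable manifold of $g^{-m}P$ and the closed local stable manifold of $g^mQ$;
\item[-] $T_YW^u(P)$ and $T_YW^s(Q)$ are graphs of linear maps of norm at most one over the $x$-space and the $(x,y')$-space, respectively.
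\end{enumerate}
The set $\mathscr K$ is closed in $\mathscr U$, by compactness and the $C^n$-continuity of local invariant manifolds. A tangency point does not belong to $\Lambda_g$, and its orbit accumulates only on $\Lambda_g$. Hence countably many such sets $\mathscr K$ contain every $g\in\mathscr U$ with a $(u,n)$-tangency. It suffices to show that each $\mathscr K$ has empty interior.

Let $g\in\mathscr K$. Take a bump function $\chi$ supported in $\mathbf B_2$ and equal to one near $\overline{\mathbf B}_1$. For small $v\in J_0$ put
$$g_v=\theta_v\circ g,\qquad\theta_v(x,y',y'')=\big(x,y',y''+\chi(x,y',y'')\,v(x)\big).$$
Then $\Lambda_{g_v}=\Lambda_g$. Suppose that $g_v\in\mathscr K$, with tangency $Y$. The orbit of $Y$ meets $\mathbf B_3$ only once. So the germ at $Y$ of its stable manifold is a germ of a stable manifold of $g$, and the germ of its unstable manifold is the image under $\theta_v$ of a germ of an unstable manifold of $g$. The tangency condition is then exactly~\eqref{e:exc}, and $v$ is exceptional for the set $\Lambda_g$ of $g$.

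By Lemma~\ref{l:press} and Proposition~\ref{p:null}, almost no $v$ is exceptional. Therefore $g$ is a $C^\infty$-limit of diffeomorphisms outside $\mathscr K$. \qed

\begin{thebibliography}{99}

\bibitem{Asa08} M.~Asaoka, Hyperbolic sets exhibiting $C^1$-persistent homoclinic tangency for higher dimensions, \emph{Proc. Amer. Math. Soc.} 136 (2008), 677--686.

\bibitem{Asa22} M.~Asaoka, Stable intersection of Cantor sets in higher dimension and robust homoclinic tangency of the largest codimension, \emph{Trans. Amer. Math. Soc.} 375 (2022), 873--908.

\bibitem{BR17} P.~G. Barrientos and A.~Raibekas, Robust tangencies of large codimension, \emph{Nonlinearity} 30 (2017), 4369; arXiv:1707.05638.

\bibitem{BR21} P.~G. Barrientos and A.~Raibekas, Robust degenerate unfoldings of cycles and tangencies, \emph{J. Dynam. Differential Equations} 33 (2021); arXiv:1907.01089.

\bibitem{Ber16} P.~Berger, Generic family with robustly infinitely many sinks, \emph{Invent. Math.} 205 (2016), 121--172.

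\bibitem{BCP17} P.~Berger, S.~Crovisier and E.~Pujals, Iterated functions systems, blenders, and parablenders, in \emph{Recent Developments in Fractals and Related Fields}, Birkh\"auser, 2017.

\bibitem{BD96} C.~Bonatti and L.~J. D\'iaz, Persistent nonhyperbolic transitive diffeomorphisms, \emph{Ann. of Math.} 143 (1996), 357--396.

\bibitem{BD12} C.~Bonatti and L.~J. D\'iaz, Abundance of $C^1$-robust homoclinic tangencies, \emph{Trans. Amer. Math. Soc.} 364 (2012), 5111--5148.

\bibitem{BR75} R.~Bowen and D.~Ruelle, The ergodic theory of Axiom A flows, \emph{Invent. Math.} 29 (1975), 181--202.

\bibitem{DO80} A.~Douady and J.~Oesterl\'e, Dimension de Hausdorff des attracteurs, \emph{C. R. Acad. Sci. Paris} 290 (1980), 1135--1138.

\bibitem{GTS07} S.~Gonchenko, D.~Turaev and L.~Shilnikov, Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps, \emph{Nonlinearity} 20 (2007), 241--275.

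\bibitem{LY85} F.~Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms. I, \emph{Ann. of Math.} 122 (1985), 509--539.

\bibitem{Min24} D.~Mints, High order homoclinic tangencies of corank 2, arXiv:2404.08989.

\bibitem{MT26} D.~Mints and D.~Turaev, High order tangencies, paratangencies, and universal dynamics, arXiv:2611.29561.

\bibitem{MY01} C.~G. Moreira and J.-C. Yoccoz, Stable intersections of regular Cantor sets with large Hausdorff dimensions, \emph{Ann. of Math.} 154 (2001), 45--96.

\bibitem{New70} S.~E. Newhouse, Nondensity of Axiom A(a) on $S^2$, \emph{Proc. Sympos. Pure Math.} 14 (1970), 191--202.

\bibitem{New79} S.~E. Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, \emph{Publ. Math. IH\'ES} 50 (1979), 101--151.

\bibitem{Pal60} R.~S. Palais, Extending diffeomorphisms, \emph{Proc. Amer. Math. Soc.} 11 (1960), 274--277.

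\bibitem{RS76} L.~P. Rothschild and E.~M. Stein, Hypoelliptic differential operators and nilpotent groups, \emph{Acta Math.} 137 (1976), 247--320.

\bibitem{Yom83} Y.~Yomdin, The geometry of critical and near-critical values of differentiable mappings, \emph{Math. Ann.} 264 (1983), 495--515.

\bibitem{YC04} Y.~Yomdin and G.~Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}
\end{document}
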